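\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{\Large Patterns of Resemblance and $\Pi^1_n$-Comprehension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\R}{\mathcal R}
\newcommand{\Rhat}{\widehat{\mathcal R}_2^+}
\newcommand{\CA}[1]{\Pi^1_{#1}\mbox{-}\mathsf{CA}_0}
\newcommand{\bb}{\mathfrak b}
\newcommand{\SSS}{\mathbf S}
\newcommand{\ssum}{\mathit{sum}}
\newcommand{\cit}[1]{[\ref{#1}]}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\maketitle

\noindent{\small {\bf Abstract.}
We show that the ordinal described by Carlson's additive patterns of
resemblance of order two is the proof-theoretic ordinal of $\CA2$. For every
$n\geq1$, additive patterns of order $n$ and pure patterns of order $n+1$ reach
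the ordinal of $\CA n$. For $n\geq 2$, this is exactly the ordinal needed to
satisfy the additive reflection conditions of order $n$.}

\bigskip

For $1\leq n\leq\omega$, Carlson's structure $\R_n$ consists of the class $ORD$
of ordinals, its ordering, and a relation $\leq_k$ for each finite $k$ with
$1\leq k\leq n$. These relations are determined by the recursion
$$\alpha\leq_k\beta\quad\mbox{iff}\quad
\R_n\!\upharpoonright\!\alpha\ \preceq_{\Sigma_k}\ \R_n\!\upharpoonright\!\beta .$$
The same recursion, with $0$ and the graph of addition added to the language,
gives $\R_n^+$. The finite substructures of $\R_n$ and $\R_n^+$ give the
{\it pure} and the {\it additive patterns of resemblance} of order $n$. A
pattern names the ordinals in its pointwise minimal occurrences, and the
ordinals which have names make up the {\it core}.

Patterns were proposed as a source of ordinal notations for strong theories,
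with second order arithmetic $\mathsf Z_2$ as the conjectured limit of the
finite orders (Section 13 of \cit{Ca01}; see also \cit{Fr}). Write $|T|$ for the
proof-theoretic ordinal of $T$. The core of $\R_1$ is $\varepsilon_0$
\cit{Ca01}. The cores of $\R_1^+$ and $\R_2$ are both $|\CA1|$, by work of
Wilken and of Carlson and Wilken \cit{Wi07}, \cit{CW}, \cit{Wi18}. In
\cit{Ca09}, Carlson proved that patterns of order two give a computable well
ordering over a wide class of arithmetic structures. There, and in the
recurrence theorems of \cit{Ca16}, elementarity is replaced by conditions on
coverings. We write $\Rhat$ for the additive structure defined in that way. We
know of no earlier determination of its core.

Our {\it Main Theorem} says that
\begin{center}
the core of $\Rhat$ is $|\CA2|$,
\end{center}
and that the core of $\R_2^+$ has the same order type. Carlson's notation system
is therefore a notation system for $\Pi^1_2$-comprehension. The two inequalities
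come from results about all finite orders.

The {\it Lower Bound Theorem} says that the cores of $\R_n^+$ and $\R_{n+1}$
have order type at least $|\CA n|$. Hence the core of $\R_\omega$ has order type
at least $|\mathsf Z_2|$. It was suggested in \cit{Wi21} that pure patterns of
finite order might just suffice for the theories of $\Pi_m$-reflection. Since
$\CA2$ proves that those theories have well founded models, $\R_3$ is already
beyond them.

The proof uses only two reflection properties, which extend the covering
conditions of \cit{Ca16} to every order. We call a structure with these
properties {\it sound}. The {\it Upper Bound Theorem} says that, for $n\geq2$,
there are sound structures on ordinals below $|\CA n|$ with $\leq_n$-chains of
any given finite length. So the additive lower bound is the best one that
soundness allows. At order two, Carlson's Categoricity Theorem carries the upper
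bound over to $\Rhat$ and $\R_2^+$. We have no such transfer for $n\geq3$, and
we do not prove an upper bound for the cores of $\R_n$ and $\R_n^+$ themselves
at those orders.

For the lower bound we run a proof as a backtracking computation and measure its
states by patterns. The computation is in the tradition of the substitution
method (see \cit{Av}) and of the interpretation of choice by Berardi, Bezem and
Coquand \cit{BBC}. The idea of suspending a derivation and using it later at a
higher level goes back to Buchholz's $\Omega$-rule \cit{Bu} and its extension by
Towsner \cit{To}. For the upper bound we adapt Carlson's method of closing a
pattern under generating rules \cit{Ca01}, \cit{Ca09}. Obtaining $\leq_1$ from
admissibility is related to Freund's argument in \cit{Fr}, and Hunter \cit{Hu}
used stable ordinals to reflect finite configurations in the Bashicu matrix
system. We make no use of the ordinal analyses of Rathjen \cit{Ra} and Arai
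\cit{Ar}.

Section \ref{sp} fixes notation, and Section \ref{ss} introduces soundness.

Section \ref{sg} turns a proof in $\CA n$ into a strategy for a game.

Section \ref{sm} describes the computation driven by this strategy.

Section \ref{sd} proves the Main Descent Lemma and the Lower Bound Theorem.

Section \ref{sf} constructs free extensions.

Section \ref{su} proves the Upper Bound Theorem.

Section \ref{sc} deduces the Main Theorem.

\section{Preliminaries}\label{sp}

We work in $\mathsf{ZFC}$ unless another theory is named. The ordinal $|T|$ is
the supremum of the order types of the primitive recursive well orderings which
$T$ proves to be well founded. We refer to \cit{Si} for subsystems of
$\mathsf Z_2$ and to \cit{Ba} for admissible sets.

For $n\geq 2$, let $\mathsf T_n$ be the set theory $\mathsf{ATR}_0^{\rm set}$,
which includes the axiom that all sets are countable, together with $V=L$ and
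the axiom that every set belongs to some $L_\alpha$ with
$L_\alpha\prec_{\Sigma_{n-1}}L$.

\begin{fact}\label{fcons}
Every $\Pi^1_1$ theorem of $\mathsf T_n$ is a theorem of $\CA n$.
\end{fact}

This is standard; see Sections VII.3--VII.7 of \cit{Si}. In $\CA n$, the
hereditarily constructibly countable sets satisfy strong $\Sigma^1_n$ dependent
choice. This puts every real in a countable coded $\beta_n$-model, and such
models correspond to the required $L_\alpha$.

We treat the pure and the additive case together. In the additive case, the
{\it indecomposables} are the powers of $\omega$. A finite set is {\it closed}
if each of its elements is $0$, an indecomposable, or the sum of two smaller
elements of the set. A closed set contains all terms of the additive normal
forms of its elements, and each nonempty finite set lies in a closed set with
the same maximum. An {\it embedding} of a closed set is obtained by mapping its
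indecomposables increasingly to indecomposables and substituting in normal
forms. Embeddings are the same as isomorphisms for $0,+,\leq$ with closed range.
They commute with natural sums.

In the pure case, every ordinal counts as indecomposable, every finite set is
closed, and an embedding is an increasing map.

A finite closed set in a structure is {\it isominimal} if no other closed set
isomorphic to it is pointwise less than or equal to it. The {\it core} is the
union of the isominimal sets. Inequalities such as $X<Y$ and $\alpha\leq Y$
apply to all elements of the sets involved.

\section{Sound Hierarchies}\label{ss}

\begin{dfn}
A {\bf hierarchy} of order $n\leq\omega$ consists of a universe, which is $ORD$
or an indecomposable ordinal, and partial orderings
${\leq_0}\supseteq{\leq_1}\supseteq\cdots$ indexed by the finite $k\leq n$, such
that $\leq_0$ is $\leq$ and
\begin{equation}\tag{R}
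\alpha\leq\beta,\quad \alpha\leq_{k+1}\gamma,\quad \beta\leq_k\gamma
\quad\Longrightarrow\quad \alpha\leq_{k+1}\beta .
\end{equation}
\end{dfn}

By induction on $k$, this is equivalent to asking that each $\leq_{k+1}$ respect
$\leq_k$ in the sense of \cit{Ca16}.

\begin{dfn}
A {\bf block} is a tuple $\bb=(X,Y,E,\mu)$ with the following properties.
\begin{enumerate}
\item $X<Y$, the set $X\cup Y$ is finite and closed, $Y\neq\emptyset$, and
$\min Y$ is indecomposable.
\item $E$ is a finite set of triples $(x,y,k)$ with $x<y$ in $X\cup Y$.
\item $\mu$ assigns a natural number, its {\bf mark}, to each element of $Y$.
\end{enumerate}
A {\bf copy} of $\bb$ is an embedding $h$ of $X\cup Y$ which fixes $X$ and has
$h(x)<_kh(y)$ for all $(x,y,k)\in E$. It is a copy {\bf at} $\gamma$ if
$h(y)<_{\mu(y)}\gamma$ for all $y\in Y$, and it is {\bf above} $\theta$ if
$\theta<h[Y]$. The block {\bf recurs} at $\gamma$ if $\gamma>0$ and it has a
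copy at $\gamma$ above each $\theta<\gamma$.
\end{dfn}

The triples in $E$ need not be true of $X\cup Y$ itself. Blocks which differ by
an embedding fixing $X$ have the same copies, and we identify them.

\begin{dfn}
A hierarchy is {\bf sound} if, whenever $k\geq 1$ and $\alpha<_k\beta$, the
ordinal $\alpha$ is indecomposable and the following hold.
\begin{itemize}
\item[$(D_k)$] If a block has $X<\alpha$, marks less than $k$, and a copy $h$ at
$\beta$ with $\alpha\leq h[Y]$, then it recurs at $\alpha$.
\item[$(U_k)$] If a block with marks less than $k-1$ recurs at $\alpha$, then it
recurs at $\beta$.
\end{itemize}
\end{dfn}

The condition $(U_1)$ is vacuous. Consider the block consisting of one
indecomposable with mark $0$. By $(D_1)$ it recurs at $\alpha$, so $\alpha$ is a
limit of indecomposables. If $k\geq2$, then so is $\beta$.

For $k\leq 2$ these are the covering conditions of \cit{Ca09} and \cit{Ca16},
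with $(D_2)$ and $(U_2)$ corresponding to $\leq_2\downarrow$ and
$\leq_2\uparrow$. To pass from blocks to coverings, let $E$ list all true
triples. In the other direction, enlarge $X$ to obtain cofinally many copies,
and note that among cofinally many copies one isomorphism type occurs cofinally.
We can therefore quote Carlson's results, for the arithmetic structure
$(ORD,0,+,\leq)$, as follows. Part 1 is from \cit{Ca09}. Parts 2--4 are the
Categoricity Theorem of \cit{Ca11} and its two corollaries.

\begin{fact}[Carlson]\label{fcat}
Let $\mathcal B$ be a sound additive hierarchy of order $2$ on an ordinal
$\lambda$.
\begin{enumerate}
\item $\Rhat$ is a sound hierarchy, and its core is an initial segment of $ORD$.
\item The core of $\mathcal B$ is isomorphic to an initial segment of the core
of $\Rhat\!\upharpoonright\!\lambda$.
\item If $\mathcal B$ has $\leq_2$-chains of every finite length, its core is
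isomorphic to the core of $\Rhat$.
\item The cores of $\R_2^+$ and $\Rhat$ are isomorphic.
\end{enumerate}
\end{fact}

\begin{lem}\label{lsound}
For $n\leq\omega$, $\R_n$ and $\R_n^+$ are sound hierarchies, and each of their
relations $\leq_k$ has an infinite chain.
\end{lem}
\pf Transitivity and (R) are general properties of $\Sigma_k$-elementarity. The
elementary initial segments of the restriction to $\omega_1$ form a chain.

In the additive case, $\alpha<_1\beta$ implies that $\alpha$ is indecomposable:
a sum of two smaller ordinals equal to $\alpha$ would exist in $\beta$ and not
in $\alpha$. If $\alpha<_2\beta$, then $\beta$ is also indecomposable, because
closure under addition is $\Pi_2$.

Let $C_0(y)$ be $y=y$, and for $j\geq1$ let $C_j(y)$ be the $\Pi_j$ formula
$$\forall z\,(y<z\wedge C_{j-1}(z)\rightarrow y\leq_j z).$$
Say $C_j$ is {\it correct} in $\gamma$ if it defines $\{y:y<_j\gamma\}$ there.
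Suppose $C_{j-1}$ is correct in $\gamma$ and holds above each element of
$\gamma$. Then $C_j$ is correct in $\gamma$. Indeed, $y<_j\gamma$ implies
$C_j(y)$ by (R). Conversely, assume $C_j(y)$. Then $y<_{j-1}\gamma$. A
$\Sigma_j$ statement with parameters below $y$ which is true in $\gamma$ has its
witnesses below some $z$ with $y<z<_{j-1}\gamma$. It is true in $z$, and hence
in $y$.

Assume $\alpha<_k\beta$. We claim $C_j$ is correct in $\alpha$ and $\beta$ for
all $j<k$. Suppose this holds for some $j\leq k-2$. Since $C_j(\alpha)$ holds in
$\beta$, the sentence $\forall u\exists z\,(u<z\wedge C_j(z))$ holds in
$\alpha$. It is $\Pi_{j+2}$, so it holds in $\beta$. By the last paragraph,
$C_{j+1}$ is correct in both.

Let $\bb$ have $X<\alpha$ and marks at most $j$, where $j<k$. Let $\chi(u)$ be
the $\Sigma_{j+1}$ formula saying that some increasing map $g$ on $X\cup Y$
fixes $X$, satisfies $E$, has $u<g[Y]$, and has $C_{\mu(y)}(g(y))$ for $y\in Y$.
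In the additive case, add that $g$ preserves the graph of addition and that
$u+g(\min Y)=g(\min Y)$.

In $\gamma\in\{\alpha,\beta\}$, $\chi(u)$ says that $\bb$ has a copy at $\gamma$
above $u$. The only thing to check is that, in the additive case, $g$ can be
replaced by an embedding. Send each indecomposable $y$ to the leading term of
$g(y)$. This is increasing, since $y<y'$ gives $g(y)+g(y')=g(y')$. The resulting
embedding $h$ fixes $X$, is above $u$, satisfies $h\leq g$, and agrees with $g$
wherever the value of $g$ is indecomposable. So positive marks and triples with
index at least $2$ are unaffected, and triples with index $1$ are preserved by
(R).

Now $(D_k)$ follows by reflecting $\chi(u)$, and $(U_k)$ by transferring
$\forall u\,\chi(u)$ from $\alpha$ to $\beta$. \qed

\section{The Comprehension Game}\label{sg}

Until the end of Section \ref{sd}, fix $n\geq1$ and a primitive recursive well
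ordering $\prec$ which $\CA n$ proves to be well founded.

Terms are built from number variables and numerals by primitive recursive
functions and by applying function variables or function {\it names}. A formula
has {\it level} $0$ if it is $\forall t\,R$ with $R$ quantifier free. It has
level $k+1$ if it is $\forall g\,\neg\psi$ with $g$ a function variable and
$\psi$ of level $k$. A {\it label} is a formula $\varphi(e)$ of level at most
$n$ with no free variable other than the number variable $e$.

A position of the game consists of finitely many names, a finite initial segment
of values for each name, and finitely many {\it asserted} sentences. Some names
are {\it declared} and carry labels. At the start there is only one name $f$,
which is undeclared. Player I has two kinds of move.

He may {\it declare} a new name, with a label involving only existing names.

He may {\it ask} for the first missing value $g(e)$ of a name $g$. If $g$ is
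undeclared, Player II records any value. If $g$ has label $\varphi$, she gives
one of the following answers.
\begin{itemize}
\item {\it Positive.} She records $0$ and asserts $\varphi(e)$.
\item {\it Negative, when $\varphi(e)$ is $\forall t\,R(e,t)$.} She records a
number $t$ and asserts $\neg R(e,t)$.
\item {\it Negative, when $\varphi(e)$ is $\forall g\,\neg\psi(e,g)$.} She
records $1$, adds a new undeclared name $g'$, and asserts $\psi(e,g')$.
\end{itemize}
A position is {\it lost} for II in any of the following cases. We say that
values {\it refute} a quantifier free sentence if they suffice to evaluate it
and it comes out false.
\begin{itemize}
\item[(L1)] The recorded values of $f$ are not strictly $\prec$-descending.
\item[(L2)] The recorded values refute an asserted quantifier free sentence.
\item[(L3)] $\forall t\,R(t)$ is asserted and the recorded values refute some
$R(t)$.
\item[(L4)] Sentences $\forall g\,\neg\psi(g)$ and $\psi(g')$ are both asserted.
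\end{itemize}
A {\it round} is either a declaration or a nonempty run of questions and answers
about one name, whose length I announces in advance.

\begin{lem}\label{lgame}
For some $r\in\omega$, I can force a lost position within $r$ rounds.
\end{lem}
\pf Assume not. Expand $\omega$ by the primitive recursive functions and the
relation ``from position $p$, II can survive $r$ rounds''. Let $M$ be a
countable proper elementary extension and let $r\in M$ be nonstandard. Play
$\omega$ rounds in $M$, choosing the answers so that II can survive $r-i$
further rounds after round $i$. As $M$ is countable, we can choose the moves of
I so that
\begin{itemize}
\item every name which appears receives a value at every element of $M$, and
\item the labels declared are exactly the standard labels with numerals from $M$
and names which appear.
\end{itemize}
The names determine a family $\mathcal F$ of functions on $M$.

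We claim every assertion is true in $(M,\mathcal F)$. For quantifier free
sentences and those of level $0$, this holds because (L2) and (L3) never occur.
Proceed by induction on the level. Suppose $\forall g\,\neg\psi(g)$ is asserted
and $g'$ is a name. Some name has the label $\psi(g')$, in which $e$ does not
occur. By (L4), the answer at $0$ for this name is negative. The accompanying
assertion is true by the induction hypothesis, so $\psi(g')$ is false. This
proves the claim.

If $q$ has label $\forall t\,R(e,t)$, then $\forall t\,R(e,t)$ is equivalent to
$R(e,q(e))$. So every arithmetical formula with parameters is equivalent to a
quantifier free one. Taking for $R$ the complement of a graph, we see that
$\mathcal F$ contains every function whose graph is arithmetical in parameters.
Each bounded part of a function in $\mathcal F$ is coded in $M$, so its zero set
satisfies induction. The zero sets therefore form a model of $\mathsf{ACA}_0$
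whose functions are those in $\mathcal F$.

By Skolem functions and pairing, each $\Pi^1_n$ formula is equivalent in this
model to a formula $\varphi$ of level $n$. If $q$ has label $\varphi$, its zero
set is $\{e:\varphi(e)\}$. So the model satisfies $\CA n$. But $f$ is
$\prec$-descending by (L1), a contradiction. \qed

Fix such an $r$ and a winning strategy for I. Its {\it nodes} are the partial
plays which follow it, stopped as soon as a round ends in a lost position. A
node is a {\it declaration} or {\it question} node if I is about to declare or
ask, a {\it waiting} node if II is about to answer, and {\it terminal}
otherwise.

Give each node a {\it budget} $(d,s)$. A terminal node has budget $(1,0)$. If
the next move belongs to round $i$, where $1\leq i\leq r$, let $d=3(r-i)+4$ and
let $s$ be the number of moves of both players left in that round. Each move
lowers the budget lexicographically, and a declaration lowers $d$ by at
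least $3$.

\section{States and Transitions}\label{sm}

The computation below plays for II. It answers each new question positively and
stores its own progress as a {\it continuation}. When the strategy produces a
counterexample to that answer, the continuation is resumed with the negative
answer.

A {\it state} consists of a finite sequence $\sigma$ of numbers and a finite
ordered tree with the data listed below, subject to (S1)--(S4). The vertices
other than leaves are {\it frames}, and they also serve as function names.
Ancestors are always proper. The last leaf is {\it active}.
\begin{enumerate}
\item Each frame $w$ has a label $\varphi_w$ whose names are among $f$ and the
ancestors of $w$.
\item Each child of a frame $w$ has a {\it table}, which assigns {\it entries}
to finitely many numbers.
\begin{itemize}
\item A {\it positive} entry has value $0$ and points to an earlier child of
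$w$, its {\it continuation}.
\item If $\varphi_w$ has level $0$, a {\it negative} entry is a number $t$ and
has value $t$.
\item Otherwise, a negative entry is a triple $(g,w',e')$ and has value $1$.
Here $g$ is $f$ or an ancestor of $w$, and $w'$ is an ancestor of $w$. We say
the entry {\it cites} $w'$.
\end{itemize}
\item Each leaf $u$ has a node $\nu_u$ of the strategy and a map $\pi_u$ sending
the names of $\nu_u$ to $f$ or to ancestors of $u$, with $\pi_u(f)=f$.
\end{enumerate}
If $w$ is an ancestor of a vertex $u$, the entries and values of $w$ {\it seen
from} $u$ are those in the table of the child of $w$ on the path to $u$. The
values of $f$ seen from any vertex are those in $\sigma$. A leaf $u$
{\it awaits} $(\pi_u(g),e)$ if $\nu_u$ is waiting for the value $g(e)$.
\begin{itemize}
\item[(S1)] If $u_0$ is the continuation of an entry of $w$ at $e$, then the
table of $u_0$ has no entry at $e$, and the last leaf of the subtree at $u_0$
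awaits $(w,e)$.
\item[(S2)] Consider a negative entry of $w$ at $e$. If $\varphi_w(e)$ is
$\forall t\,R(t)$ and the entry is $t$, the values seen from $w$ refute $R(t)$.
If $\varphi_w(e)$ is $\forall g\,\neg\psi(g)$ and the entry is $(g,w',e')$, then
$\varphi_{w'}(e')$ is $\psi(g)$ and a positive entry of $w'$ at $e'$ is seen
from $w$.
\item[(S3)] For each leaf $u$, $\pi_u$ sends a declared name with label
$\varphi$ to a frame with label $\pi_u\varphi$. Under $\pi_u$, the recorded
values of $\nu_u$ become values seen from $u$. The answers about declared names
become entries seen from $u$, of the same sign and with the same witness.
\item[(S4)] If the active leaf awaits a value, that value is seen from it.
\end{itemize}

Conditions (S2) and (S3) give the following at once.

\begin{lem}\label{lassert}
Assume $u$ is a leaf. Under $\pi_u$, a quantifier free assertion of $\nu_u$ is
verified by the values seen from $u$. Any other assertion becomes $\varphi_w(e)$
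for a positive entry of a frame $w$ at $e$ seen from $u$. This $w$ is either
$\pi_u(q)$ for a declared name $q$, or is cited by an entry of such a frame.
\end{lem}

We now list the transitions. Let $u$ be the active leaf. Whenever part of the
tree is duplicated, references within the duplicate to vertices of that part are
redirected to their duplicates. All other references are kept.

\medskip
{\it Declare.} Suppose $\nu_u$ declares $q$ with label $\varphi$. Make $u$ a
frame with label $\pi_u\varphi$ and one child. The child is a leaf with the
empty table, the next node, and the extension of $\pi_u$ by $q\mapsto u$.

\medskip
{\it Ask.} Suppose $\nu_u$ asks for $g(e)$. Advance to the waiting node. If the
awaited value is already seen from $u$, do nothing more. If it is not and
$\pi_u(g)=f$, then $e$ is the length of $\sigma$ by (S3). Append a number, the
{\it input}, to $\sigma$.

Otherwise $\pi_u(g)$ is a frame $w$, and we {\it branch}. Let $u'$ be the last
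child of $w$. Insert a duplicate $u_0$ of $u'$, with its table and subtree,
immediately before $u'$. Then add to the table of $u'$ a positive entry at $e$
with continuation $u_0$.

\medskip
{\it Receive.} Suppose $\nu_u$ is waiting. Advance it by the answer which the
awaited value or entry provides. If the answer adds a name, extend $\pi_u$ by
sending it to the first component of the entry.

\medskip
{\it Return.} Suppose $\nu_u$ is terminal by (L3). Lemma \ref{lassert} turns the
assertion $\forall t\,R(t)$ into some $\varphi_w(e)$. Let $u_0$ be the
continuation of that entry. Delete the children of $w$ after $u_0$, with their
subtrees. Enter the counterexample $t$ at $e$ in the table of $u_0$.

\medskip
{\it Call.} Suppose $\nu_u$ is terminal by (L4). Lemma \ref{lassert} turns
$\forall g\,\neg\psi(g)$ into some $\varphi_w(e)$, with continuation $u_0$, and
turns $\psi(g')$ into some $\varphi_{w'}(e')$. Make $u$ a frame with label
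$\varphi_w$. Its children are duplicates of the children of $w$ up to and
including $u_0$, with their tables and subtrees, and $u$ counts as the duplicate
of $w$. After duplicating, enter $(\pi_u(g'),w',e')$ at $e$ in the table of the
last child of $u$.

\begin{lem}\label{lprogress}
If $\sigma$ is strictly $\prec$-descending, then some transition applies. Every
transition leads to a state.
\end{lem}
\pf A terminal node at the active leaf cannot be lost by (L1), because of (S3),
or by (L2), because of Lemma \ref{lassert}. So a transition applies.

No surviving vertex loses anything seen from it. A duplicate sees, after
redirection, everything its original saw. For Call, this is because the
ancestors of $w$ look the same from $u$ as from $w$. Also, a continuation is
changed only after all entries pointing to it have been removed. So (S1)--(S3)
persist for old and duplicated data.

A new positive entry satisfies (S1) by construction, and Declare and Receive are
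defined so as to maintain (S3). The new entry in Call satisfies (S2) by the
choice of $w'$ and $e'$. The new entry in Return satisfies (S2) because
$\varphi_w$ mentions only $f$ and ancestors of $w$. Finally, the active leaf can
be waiting only after Ask, Return or Call. In each case the awaited value is
present, by (S1) in the last two. \qed

\section{The Main Descent Lemma}\label{sd}

In this section $\mathcal H$ is a sound hierarchy which is either pure of order
at least $n+1$ or additive of order at least $n$.

Each state has an ordered tree of {\it points}. A vertex $u$ contributes a point
$c_u$ and its only child $a_u$. If $w$ is a frame, the children of $a_w$ are the
points $c_u$ for the children $u$ of $w$, in order. A leaf $u$ with budget
$(d,s)$ has a path of points $a_u=p_1,p_2,\ldots,p_d$, and $p_d$ has $s$
children, called {\it spare} points. Write $x\sqsubset y$ if the point $x$ is an
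ancestor of $y$.

The {\it requirements} of the state are the following triples:
\begin{itemize}
\item $(a_w,c_u,n+1)$, for $u$ a child of $w$;
\item $(p_i,p_{i+1},n+1)$, along the path of each leaf;
\item $(a_w,a_u,n+1)$, for $u$ a leaf and $w=\pi_u(q)$ with $q$ declared;
\item $(a_{w'},a_w,k)$, if $\varphi_w$ has level $k\geq2$ and an entry in the
table of a child of $w$ cites $w'$.
\end{itemize}
A requirement $(x,y,k)$ has $x\sqsubset y$ and {\it index} $k\geq2$. The last
two clauses give:
\begin{itemize}
\item[$(*)$] If Lemma \ref{lassert} turns an assertion of $\nu_u$ of level
$k\geq1$ into $\varphi_w(e)$, then one or two consecutive requirements, of index
at least $k+1$, lead from $a_w$ to $a_u$.
\end{itemize}

\begin{dfn}
In the pure case, a {\bf realization} of a state is a map $v$ from its points
into $\mathcal H$, increasing in the preorder listing of the tree, with
$v(x)<_1v(y)$ whenever $x\sqsubset y$ and $v(x)<_kv(y)$ for each requirement
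$(x,y,k)$. Its {\bf height} is its largest value.

In the additive case, let $v$ map the points to indecomposables of $\mathcal H$,
and let $\ssum(x)$ be the natural sum of $v(y)$ over all $y\sqsupseteq x$. Then
$v$ is a {\bf realization} if:
\begin{itemize}
\item[\rm(A1)] $v(x)\leq_1\ssum(x)$ for all $x$.
\item[\rm(A2)] For each requirement $(x,y,k)$, $v(x)<_{k-1}v(y)$, and
$v(x)<v(z)$ whenever $x\sqsubset z\sqsubseteq y$.
\item[\rm(A3)] If $u$ is an earlier sibling of $u'$ and $x\sqsupseteq c_u$, then
$v(x)<v(c_{u'})$.
\end{itemize}
Its {\bf height} is the value of $\ssum$ at the root.
\end{dfn}

An additive realization need not be increasing or injective. The sums do the
work which $\leq_1$ does in the pure case, and this saves one order.

\bigskip
\noindent{\bf Main Descent Lemma.} {\it Assume a transition leads from $\SSS$ to
$\SSS'$. If $\SSS$ has a realization of height $\delta$, then $\SSS'$ has a
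realization of height less than $\delta$.}

\bigskip
\pf Let $v$ be the given realization and $u$ the active leaf. We begin with two
constructions.

\medskip
{\it Trimming.} We can replace the budget $(d,s)$ of $u$ by any
lexicographically smaller $(d',s')$ with $d'\geq1$. If $d'=d$, discard spare
points. If $d'<d$, discard the descendants of $p_{d'}$ and supply $s'$ new spare
points. In the pure case, put them strictly between $v(p_{d'})$ and
$v(p_{d'+1})$. There is room, since $v(p_{d'})<_2v(p_{d'+1})$ makes the latter a
limit. In the additive case, give them the value $1$.

By (R), the conditions on a realization still hold. The height has decreased.
Moreover, suppose $c\sqsubseteq c_u$. In the pure case, $v(c)<_1\delta$ and all
values are now below $\delta$. In the additive case, the new $\ssum(c)$ is less
than the old one, and $v(c)$ is $<_1$ the old one.

\medskip
{\it The block of a subtree.} Let $Z$ consist of a point $z$ and the full
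subtrees at an initial segment of its children. In the pure case, let $X$ be the
set of values of the points before $z$, and let $Y=v[Z]$.

In the additive case, let $\ssum_Z$ denote sums computed within $Z$. Take a
closed set with maximum $\ssum_Z(z)$ which contains $v(x)$ and $\ssum_Z(x)$ for
all $x\in Z$, and also all values of $v$ below $v(z)$. Let $X$ be its part below
$v(z)$ and $Y$ the rest.

In both cases $\min Y=v(z)$. Let $\bb_Z$ be the block on $X$ and $Y$ which lists
all true triples and has all marks $0$. If $h$ is a copy of $\bb_Z$, then
$h\circ v$ satisfies all conditions on a realization within $Z$. A requirement
$(x,y,k)$ with $x\notin Z$ and $y\in Z$ has $v(x)\in X$; in the additive case
this follows from (A2). So the conditions it places on points of $Z$ are
preserved too.

\medskip
{\bf Case 1:} Receive, or Ask without branching. Trim to the new budget.

\medskip
{\bf Case 2:} Declare. Let $(d',s')$ be the new budget. Since $d'+2<d$, we can
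trim to $(d'+2,s')$. Keep $p_1$ as $a_u$, use $p_2$ as the point $c$ of the new
leaf, and use $p_3,\ldots,p_{d'+2}$ as its path. The new requirements follow
from old ones by transitivity.

\medskip
{\bf Case 3:} Return. Restrict $v$ to the remaining points. No requirement is
added. The last point has been deleted, so the height decreases.

\medskip
{\bf Case 4:} Ask with branching at the child $u'$. First trim to the new
budget. Let $c=c_{u'}$ and let $Z$ be the full subtree at $c$. By the remark on
trimming and $(D_1)$, $\bb_Z$ recurs at $v(c)$.

In the pure case, use a copy at $v(c)$ for the subtree of $u_0$, and keep $v$
elsewhere.

In the additive case, take copies $h$ and $h'$ at $v(c)$ with $h[Y]<h'[Y]$. Use
$h\circ v$ for the subtree of $u_0$ and $h'\circ v$ for that of $u'$. The values
belonging to earlier siblings are in $X$, so (A3) holds. All values in the two
subtrees are below the indecomposable $v(c)$, and so is their natural sum. Hence
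$\ssum$ decreases at each ancestor of $c$, and (A1) persists there by (R).

\medskip
{\bf Case 5:} Call. Let $w$, $u_0$, $w'$ be as in the transition, and let
$k\geq1$ be the level of $\varphi_w$. Let $Z$ consist of $a_w$ and the points
belonging to the subtrees of the children of $w$ up to $u_0$. A continuation is
never a last child, so $u_0$ has a next sibling $u_1$. Put $b=c_{u_1}$. We will
choose a copy $h$ of $\bb_Z$ and use $h\circ v$ on the duplicate of $Z$, which
replaces the subtree at $a_u$. Below, $v(a_u)$ always means the old value.

Consider the pure case. Change the mark of $v(a_w)$ to $k-1$. Since
$v(a_w)<_{n+1}v(b)$, the identity is a copy at $v(b)$, and the block recurs at
$v(a_w)$ by $(D_k)$. By $(*)$, $v(a_w)<_{k+1}v(a_u)$. So the block recurs at
$v(a_u)$ by $(U_{k+1})$. Let $h$ be a copy at $v(a_u)$ above $v(c_u)$. By (R),
$v(c_u)$ is $<_1$ each new value.

The only requirement which is neither old nor a duplicate is $(a_{w'},a_u,k)$,
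and it arises only if $k\geq2$. As $\varphi_{w'}$ has level $k-1$, $(*)$ gives
$v(a_{w'})<_kv(a_u)$. The mark gives $h(v(a_w))<_{k-1}v(a_u)$. So
$v(a_{w'})<_kh(v(a_w))$ by (R). All values are now below $v(a_u)\leq\delta$.

Consider the additive case. By (A2) and (A3), all values on $Z$ are below
$v(b)$. So $\ssum_Z(a_w)<v(b)$, and $v(a_w)<_nv(b)$. By $(*)$,
$v(a_w)<_kv(a_u)$.

If $k=1$, use $(D_1)$ to choose a copy $h$ at $v(a_w)$. If $k\geq2$, change the
mark of $v(a_w)$ to $k-2$. The block recurs at $v(a_w)$ by $(D_{k-1})$, and then
at $v(a_u)$ by $(U_k)$. By $(*)$, $v(a_{w'})<_{k-1}v(a_u)$. Let $h$ be a copy at
$v(a_u)$ above $v(a_{w'})$. Then $v(a_{w'})<_{k-1}h(v(a_w))$ by (R), as the new
requirement demands.

It remains to check the second half of (A2) at the old points. A duplicated
requirement starting at some $x\notin Z$ now also passes through the points $z$
with $a_w\sqsubseteq z\sqsubseteq c_u$. For these, $v(x)<v(a_w)\leq v(z)$ by
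(A2) and $(*)$. Likewise, if $k\geq 2$, then $v(a_{w'})<v(z)$ for
$a_{w'}\sqsubset z\sqsubseteq c_u$.

Finally, all new values are below the indecomposable $v(a_u)$. So $\ssum$
decreases at $c_u$ and at its ancestors. This preserves (A1) and lowers the
height. \qed

\begin{thm}\label{tlow}
{\bf (Lower Bound Theorem)} Assume $n\geq1$ and $\eta<|\CA n|$. There is
$m\in\omega$ with the following property. If $\xi$ is the top of a
$\leq_{n+1}$-chain of length $m$ in a sound pure hierarchy, or of a
$\leq_n$-chain of length $m$ in a sound additive hierarchy, then the part of the
core below $\xi$ has order type greater than $\eta$.
\end{thm}
\pf Choose $\prec$ of order type at least $\eta$, with a strategy as in Section
\ref{sg}. Let $(d,s)$ be the budget of its first node, and let $m=d+3$. Suppose
$\xi_0,\ldots,\xi_{d+2}=\xi$ is a chain as described.

The initial state has empty $\sigma$ and a single leaf $u$, carrying the first
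node. Send $c_u$ to $\xi_0$ and $p_i$ to $\xi_i$. Place the spare points between
$\xi_d$ and $\xi_{d+1}$ in the pure case, and at $1$ in the additive case. This
is a realization of height less than $\xi$.

For a realizable state $\SSS$, let $\delta(\SSS)$ be the least height of a
realization. This ordinal is in the core. To see this, take a realization of
that height. Put its values, and its sums in the additive case, into a closed
set $W$ with maximum $\delta(\SSS)$. Some isominimal $W'\cong W$ is pointwise at
most $W$. The isomorphism carries the realization to another one, so
$\max W'=\delta(\SSS)$.

Suppose there is an increasing map $j$ from the part of the core below $\xi$
into $\prec$. Start at the initial state, and use $j(\delta(\SSS))$ whenever the
transition from $\SSS$ needs an input. By the Main Descent Lemma, $\delta$ drops
at every transition. So $\sigma$ stays strictly descending, and by Lemma
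\ref{lprogress} the transitions go on forever. This gives an infinite descending
sequence of ordinals, a contradiction. \qed

\begin{cor}\label{clow}
For $n\geq1$, the cores of $\R_n^+$ and $\R_{n+1}$ have order type at least
$|\CA n|$. The cores of $\R_\omega$ and $\R_\omega^+$ have order type at least
$|\mathsf Z_2|$.
\end{cor}
\pf Use Lemma \ref{lsound} and Theorem \ref{tlow}. \qed

\section{Free Extensions}\label{sf}

Fix a finite order $n$. This section and the next apply to both the pure and the
additive case.

For a linear ordering $I$, let $\langle I\rangle$ be $I$ in the pure case. In
the additive case, let it be the set of finite nonincreasing formal sums from
$I$, ordered and added as normal forms. The elements of $I$ are its
indecomposables, and the definitions of Section \ref{ss} make sense on it. If
$I$ is well ordered, we identify $\langle I\rangle$ with an ordinal.

\begin{dfn}
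A {\bf base} is a pair $(\mathcal A,S)$, where $\mathcal A$ is a hierarchy on a
countable ordinal $\ell$ and $S\subseteq\ell$ is a set of indecomposables. We
require that $S$ be closed under $\leq_1$-predecessors and that each element of
$S$ be $\leq_1$ all larger elements. The base is {\bf trivial} if $\mathcal A$
has no indecomposables.

An {\bf extension} of the base is a hierarchy $\mathcal B$ on an ordinal greater
than $\ell$ such that:
\begin{enumerate}
\item $\mathcal B\!\upharpoonright\!\ell=\mathcal A$.
\item For $x<\ell\leq y$, $x\leq_1y$ iff $x\in S$.
\item $\mathcal B$ is sound, except that $(D_1)$ is not required when
$\alpha\in S$.
\end{enumerate}
A {\bf request} is a block with $X\subseteq\ell$ and all marks $0$. An extension
{\bf meets} it if it contains a copy above $\ell$.
\end{dfn}

\begin{lem}\label{lfree}
From a base, an enumeration of $\ell$ and a request, one can uniformly define a
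structure $\mathcal F$ which is arithmetical in these data and has the following
property. If some extension meets the request, then $\mathcal F$ is well ordered
and is itself an extension meeting the request. For the trivial base, the
ordering of $\mathcal F$ is primitive recursive.
\end{lem}
\pf Let $I$ be the set of indecomposables of $\mathcal A$. At stage $t$ we have
a finite linear ordering $N_t$ of new indecomposables, placed above $I$, and
finitely many {\it demands} $x<_ky$. Let $\mathcal F_t$ be
$\langle I\cup N_t\rangle$ with the least relations which
\begin{itemize}
\item contain the relations of $\mathcal A$, the demands, and $x<_1y$ for
$x\in S$ and $x<y$, and
\item are reflexive, transitive and nested, and satisfy (R).
\end{itemize}
Stage $0$ consists of new indecomposables for those in the set $Y$ of the
request, with demands saying that they give a copy.

To {\it insert} a block at $z\in N_t$, add new indecomposables immediately below
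$z$, one for each indecomposable of its set $Y$, and demand that they give a
copy at $z$. The following tasks are available at stage $t$, for $a<_kb$ in
$\mathcal F_t$.
\begin{itemize}
\item[(T1)] Suppose $a\in N_t$. Take a block with $X<a\leq Y$ and marks less
than $k$, for which the identity is a copy at $b$. Insert it at $a$.
\item[(T2)] Suppose $a<\ell$ and $b\in N_t$. Take a block with marks less than
$k-1$ which recurs at $a$ in $\mathcal A$. Insert it at $b$.
\item[(T3)] Suppose $b\in N_t$ and $a\in N_s$, where $s\leq t$. Take a block
with marks less than $k-1$, for which the identity is a copy at $a$ in
$\mathcal F_t$. Assume $X\subseteq\mathcal F_s$, and assume $Y$ lies above every
element of $\mathcal F_s$ less than $a$. Insert it at $b$.
\end{itemize}
There are countably many tasks, and an available task remains available. Perform
at most one at each stage, so that every task which becomes available is
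performed infinitely often. Let $\mathcal F$ be the union.

For the trivial base there are no tasks (T2). List the others together with
finite derivations of the relations they use, and skip a stage if the derivation
under consideration is not yet valid. If each new indecomposable is named by its
stage and position, the ordering is primitive recursive.

Now assume an extension $\mathcal B$ meets the request. An {\it interpretation}
of $\mathcal F_t$ is an embedding $g$ into $\mathcal B$ which fixes
$\mathcal A$, sends $N_t$ above $\ell$, and satisfies the demands. It preserves
all relations of $\mathcal F_t$, by their minimality. By assumption,
$\mathcal F_0$ has an interpretation.

\medskip
{\bf Claim.} Every interpretation $g$ of $\mathcal F_t$ extends to
$\mathcal F_{t+1}$. If a block is inserted at $z$, the new indecomposables can
be sent above any given $\theta<g(z)$.

\medskip
Argue by induction on $t$. It suffices to show that the block, with $X$ replaced
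by $g[X]$, recurs at $g(z)$. We can then take a copy above $\theta$, $\ell$ and
the finitely many elements of $g[N_t]$ below $g(z)$. For (T1), recurrence
follows from $(D_k)$, since $g(a)\notin S$. For (T2), it follows from $(U_k)$.

For (T3), call the interval between $a$ and the smaller elements of
$\mathcal F_s$ the {\it gap}. Let $\theta'<g(a)$. By the induction hypothesis,
the restriction of $g$ to $\mathcal F_s$ can be extended stage by stage to an
interpretation $g'$ of $\mathcal F_t$. An indecomposable enters the gap only by
an insertion at $a$ or at an indecomposable already in the gap. So we can send
all of them above $\theta'$. Then $g'$ gives a copy of the block over $g[X]$, at
$g(a)$ and above $\theta'$. Thus the block recurs at $g(a)$, and by $(U_k)$ it
recurs at $g(b)$. This proves the claim.

\medskip
Choosing least extensions, we obtain an embedding $g:\mathcal F\to\mathcal B$
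which fixes $\mathcal A$ and preserves all relations. So $\mathcal F$ is well
ordered and satisfies conditions 1 and 2 on an extension. We may add one extra
indecomposable at the bottom of the new part, with no demands, if the first new
indecomposable is $\min N_0$; it can be sent to $\ell$ and plays no role below.
Then $\mathcal F$ contains a copy of the request above $\ell$.

For condition 3, assume $a<_kb$ in $\mathcal F$. We may assume $b\geq\ell$.
Since $g(a)<_kg(b)$, $a$ is indecomposable, and so is $b$ if $k\geq2$. A block
inserted infinitely often at a point recurs there. So if $a$ is new, $(D_k)$
holds by (T1). If $a<\ell$, then $g$ turns a copy at $b$ into a copy at $g(b)$.
Unless $k=1$ and $a\in S$, the block recurs at $a$ in $\mathcal B$, hence in
$\mathcal A$.

If $a<\ell$, then $(U_k)$ holds by (T2). Suppose $a$ is new and a block with
marks less than $k-1$ recurs at $a$. Choose $s$ with
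$X\cup\{a\}\subseteq\mathcal F_s$. By (T1), the gap is nonempty, so some copy at
$a$ lies in the gap. This copy yields a task (T3), and therefore the block
recurs at $b$. \qed

\section{The Upper Bound Theorem}\label{su}

Fix $n\geq2$ and a natural number $m$. Until Theorem \ref{tup} we argue in
$\mathsf T_n$.

Let $K_0$ be the class of $\xi$ such that $L_\xi$ is admissible, is a limit of
admissibles, and satisfies ``every set is countable''. Let $K$ consist of $K_0$
and its limit points. Call $\alpha$ {\it stable} if
$L_\alpha\prec_{\Sigma_{n-1}}L$. Such an $L_\alpha$ is admissible and inherits
all true $\Pi_2$ sentences. As the stable ordinals are unbounded, each belongs
to $K_0$, and then each is also a limit of $K_0$. Fix a stable $\lambda$ with
$m$ stable ordinals below it. All recursions and inductions below take place in
$L_\lambda$.

We define hierarchies $\mathcal A_\eta$ on ordinals $\ell_\eta$, each an initial
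segment of the later ones. Put $S_\eta=K\cap\eta$. By pairing, let ordinals code
requests in such a way that, for $\xi\in K$, each request with $X<\xi$ is coded
by cofinally many successor ordinals below $\xi$. Start with the trivial base
and take unions at limits. The {\it plain extension} of $\mathcal A_\eta$ has
one more indecomposable, and its only new strict relations are $x<_1y$ for
$x\in S_\eta$.
\begin{itemize}
\item Suppose $\eta\notin K$. If $\eta$ codes a request over
$(\mathcal A_\eta,S_\eta)$, form $\mathcal F$ as in Lemma \ref{lfree}, using the
$L$-least enumeration of $\ell_\eta$. If $\mathcal F$ is an extension meeting
the request, let $\mathcal A_{\eta+1}=\mathcal F$. In all other cases use the
plain extension.
\item Suppose $\eta\in K$. Take the plain extension, whose new indecomposable is
$\eta$. Add $\eta<_1y$ for all $y>\eta$ in it. Then, for $k=2,\ldots,n$ in turn,
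add $\xi<_k\eta$ for those $\xi\in S_\eta$ such that $(D_k)$ and $(U_k)$ hold
for the pair $\xi,\eta$.
\end{itemize}
The last clause makes sense because $(D_k)$ and $(U_k)$ involve only marks less
than $k$.

We need $\ell_\eta=\eta$ for $\eta\in K$. Let $\xi\in K_0$. Then $L_\xi$
contains an enumeration of each smaller ordinal. For each of its linear
orderings, it contains either a descending sequence or an isomorphism with an
ordinal. So the recursion below $\xi$ is a total $\Sigma_1$ recursion in
$L_\xi$, and $\ell_\xi=\xi$. By continuity this holds for all $\xi\in K$. In
particular, $S_\eta=K\cap\ell_\eta$ for every $\eta$. Also, $\mathcal A_\xi$ is
$\Delta_1$ over $L_\xi$, uniformly for $\xi\in K_0$.

\begin{lem}\label{lA}
Each $\mathcal A_\eta$ is a sound hierarchy.
\end{lem}
\pf By construction, whenever $x<\ell_\zeta\leq y$ we have $x\leq_1y$ iff
$x\in S_\zeta$. In particular, $(\mathcal A_\eta,S_\eta)$ is a base as soon as
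$\mathcal A_\eta$ is a hierarchy. Argue by induction on $\eta$. Limit stages are
clear. Assume $\mathcal A_\eta$ is a sound hierarchy.

\medskip
{\bf Claim 1.} $\mathcal A_{\eta+1}$ is a hierarchy, and is sound except
possibly for $(D_1)$ at elements of $K$.

\medskip
This is clear if $\eta\notin K$. Assume $\eta\in K$. Since $\eta$ is a limit and
$\mathcal A_\eta$ is sound, $(D_1)$ holds for every pair $\xi,\eta$ with
$\xi\in S_\eta$. The relations are nested, because $(D_k)$ and $(U_k)$ become
stronger as $k$ grows. It remains to check transitivity and (R) for
$\xi<\zeta<\eta$. We do this by induction on the index $k$ of the conclusion.
The case $k=1$ is clear, and for $k\geq2$ both $\xi$ and $\zeta$ are in $K$.

Assume $\xi<_k\zeta<_k\eta$. Clearly $(U_k)$ holds for $\xi,\eta$. For $(D_k)$,
take a block with $X<\xi\leq Y$ and marks less than $k$, for which the identity
is a copy at $\eta$. The elements of $Y$ below $\zeta$ have their marks at
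$\zeta$, by (R) for smaller indices. Keep these fixed, and use $(D_k)$ for
$\zeta,\eta$ to move the rest of $Y$ between $\xi$ and $\zeta$. This gives a
copy at $\zeta$. Now apply $(D_k)$ for $\xi,\zeta$.

Assume $\xi<_k\eta$ and $\zeta<_{k-1}\eta$. By transitivity for smaller indices,
a copy at $\zeta$ of a block with marks less than $k$ is a copy at $\eta$. So
$(D_k)$ holds for $\xi,\zeta$. If a block with marks less than $k-1$ recurs at
$\xi$, it recurs at $\eta$ and has a copy there above $\zeta$. By $(D_{k-1})$ it
recurs at $\zeta$. So $(U_k)$ holds for $\xi,\zeta$, and $\xi<_k\zeta$ was added
at stage $\zeta$.

\medskip
{\bf Claim 2.} $(D_1)$ holds for all pairs $\xi<\beta<\ell_{\eta+1}$ with
$\xi\in K$.

\medskip
Argue by induction on $\beta$. Suppose a block with marks $0$ and $X<\xi$ has a
copy which sends $Y$ into $[\xi,\beta)$, and let $\theta<\xi$. Choose a
successor ordinal $\zeta<\xi$ which codes this block and has
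$X\cup\{\theta\}<\ell_\zeta$.

Obtain $\mathcal B$ from $\mathcal A_{\eta+1}$ by removing all relations $x<_ky$
with $k\geq1$ and $y\geq\beta$, except those with $k=1$ and $x\in S_\zeta$. This
is a hierarchy. By Claim 1 and the induction hypothesis on $\beta$, it is an
extension of $(\mathcal A_\zeta,S_\zeta)$. It meets the request, since
$\ell_\zeta<\xi$. By Lemma \ref{lfree}, so does $\mathcal A_{\zeta+1}$. This
gives a copy at $\xi$ above $\theta$. \qed

\begin{lem}\label{lstable}
If $\alpha<\beta<\lambda$ and $\alpha,\beta$ are stable, then $\alpha<_n\beta$.
\end{lem}
\pf Let $\gamma<\lambda$ be stable. We compute complexities over $L_\gamma$, by
formulas which do not depend on $\gamma$. For $y<\gamma$, the relation
$y<_1\gamma$ says $y\in K$, so it is $\Delta_1$. Recurrence of a block at an
ordinal $y<\gamma$ is also $\Delta_1$. We show by induction that for
$2\leq k\leq n$:
\begin{itemize}
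\item[(a)] For blocks with marks less than $k-1$, recurrence at $\gamma$ is
$\Pi_{k-1}$.
\item[(b)] The relation $y<_k\gamma$ is $\Pi_{k-1}$.
\end{itemize}
A block with marks $0$ and $X<\gamma$ recurs at $\gamma$ iff it recurs at every
$\xi\in K$ with $X<\xi<\gamma$. One direction follows from $(D_1)$, and the
other holds because $K$ is cofinal in $\gamma$. This gives (a) for $k=2$. For
$k\geq3$, being a copy at $\gamma$ is $\Delta_1$ or $\Pi_{k-3}$, so recurrence
is $\Pi_{k-1}$.

For (b), $y<_k\gamma$ says that $y\in K$ and that $(D_k)$ and $(U_k)$ hold. By
(a), $(U_k)$ is $\Pi_{k-1}$. The condition $(D_k)$ is a universally quantified
implication whose hypothesis is $\Delta_1$ or $\Pi_{k-2}$ and whose conclusion
is $\Delta_1$. So it is $\Pi_{k-1}$ as well.

A block with $X<\alpha$ may be taken to lie in $L_\alpha$. If its marks are less
than $n$, having a copy at $\gamma$ above a given $\theta$ is $\Sigma_{n-1}$. If
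its marks are less than $n-1$, recurrence at $\gamma$ is $\Pi_{n-1}$. Since
$L_\alpha\prec_{\Sigma_{n-1}}L_\beta$, both $(D_n)$ and $(U_n)$ hold for
$\alpha,\beta$. \qed

\begin{thm}\label{tup}
{\bf (Upper Bound Theorem)} Assume $n\geq2$ and $m\geq1$. In both the pure and
the additive case, some ordinal less than $|\CA n|$ carries a sound hierarchy of
order $n$ with a $\leq_n$-chain of length $m$.
\end{thm}
\pf Let $\mathcal F$ be given by Lemma \ref{lfree} for the trivial base and the
request for a $\leq_n$-chain of $m$ indecomposables. By Lemma \ref{lsound}, some
extension meets this request. So $\mathcal F$ is a sound hierarchy with such a
chain, and its ordering is primitive recursive.

By Lemmas \ref{lA} and \ref{lstable}, $\mathsf T_n$ proves that some extension
in $L_\lambda$ meets the request. Applying Lemma \ref{lfree} there,
$\mathsf T_n$ proves that $\mathcal F$ is well founded. By Fact \ref{fcons}, so
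does $\CA n$. \qed

Let $\theta_n$ be the supremum, over $m$, of the least ordinal carrying a sound
pure hierarchy of order $n$ with a $\leq_n$-chain of length $m$. Define
$\theta_n^+$ in the same way from additive hierarchies. Theorems \ref{tlow} and
\ref{tup} give the following.

\begin{cor}\label{ctheta}
For $n\geq2$,
$$\theta_n^+=|\CA n|\qquad\mbox{and}\qquad |\CA{n-1}|\leq\theta_n\leq|\CA n| .$$
Hence $\sup_n\theta_n=\sup_n\theta_n^+=|\mathsf Z_2|$.
\end{cor}

\section{The Core of $\R_2^+$}\label{sc}

\begin{thm}
{\bf (Main Theorem)} The core of $\Rhat$ is the ordinal $|\CA2|$. The core of
$\R_2^+$ has order type $|\CA2|$.
\end{thm}
\pf Let $\kappa=|\CA2|$. By Corollary \ref{ctheta}, $\kappa$ is a supremum of
indecomposables, so it is indecomposable.

For each $m$, Theorem \ref{tup} gives a sound additive hierarchy of order $2$,
on an ordinal below $\kappa$, with a $\leq_2$-chain of length $m$. Its core
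contains such a chain, because every closed set has an isominimal isomorphic
copy. By part 2 of Fact \ref{fcat}, $\Rhat\!\upharpoonright\!\kappa$ has
$\leq_2$-chains of every finite length.

Apply part 3 of Fact \ref{fcat} to $\Rhat\!\upharpoonright\!\kappa$. It shows
that the core of $\Rhat$ has order type at most $\kappa$. By Theorem \ref{tlow},
the order type is at least $\kappa$. Since this core is an initial segment of
$ORD$, it equals $\kappa$. Part 4 gives the statement about $\R_2^+$. \qed

\begin{center}
REFERENCES
\end{center}

\begin{enumerate}
\item\label{Ar} T. Arai, {\it An ordinal analysis of $\Pi_N$-Collection},
arXiv:2311.12459.
\item\label{Av} J. Avigad, {\it Update procedures and the 1-consistency of
arithmetic}, Mathematical Logic Quarterly 48 (2002), pp. 3--13.
\item\label{Ba} J. Barwise, {\bf Admissible Sets and Structures},
Springer-Verlag, Berlin, 1975.
\item\label{BBC} S. Berardi, M. Bezem and T. Coquand, {\it On the computational
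content of the axiom of choice}, Journal of Symbolic Logic 63 (1998),
pp. 600--622.
\item\label{Bu} W. Buchholz, {\it The $\Omega_{\mu+1}$-rule}, in {\bf Iterated
Inductive Definitions and Subsystems of Analysis}, Lecture Notes in Mathematics
897, Springer-Verlag, Berlin, 1981.
\item\label{Ca01} T. Carlson, {\it Elementary patterns of resemblance}, Annals
of Pure and Applied Logic 108 (2001), pp. 19--77.
\item\label{Ca09} T. Carlson, {\it Patterns of resemblance of order 2}, Annals
of Pure and Applied Logic 158 (2009), pp. 90--124.
\item\label{Ca11} T. Carlson, {\it Categoricity for patterns of order 2},
arXiv:1104.1686.
\item\label{Ca16} T. Carlson, {\it Structural properties of $\R_2$ Part I},
arXiv:1603.02100.
\item\label{CW} T. Carlson and G. Wilken, {\it Tracking chains of
$\Sigma_2$-elementarity}, Annals of Pure and Applied Logic 163 (2012),
pp. 23--67.
\item\label{Fr} A. Freund, {\it Patterns of resemblance and Bachmann-Howard
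fixed points}, arXiv:2012.10292.
\item\label{Hu} R. Hunter, {\it Well-orderedness of the Bashicu matrix system},
arXiv:2307.04606.
\item\label{Ra} M. Rathjen, {\it An ordinal analysis of parameter free
$\Pi^1_2$-comprehension}, Archive for Mathematical Logic 44 (2005),
pp. 263--362.
\item\label{Si} S. Simpson, {\bf Subsystems of Second Order Arithmetic}, second
edition, Cambridge University Press, 2009.
\item\label{To} H. Towsner, {\it Proofs that modify proofs}, arXiv:2403.17922,
and {\it Polymorphic ordinal notations}, arXiv:2504.02131.
\item\label{Wi07} G. Wilken, {\it $\Sigma_1$-elementarity and Skolem hull
operators}, Annals of Pure and Applied Logic 145 (2007), pp. 162--175.
\item\label{Wi18} G. Wilken, {\it Pure patterns of order 2}, Annals of Pure and
Applied Logic 169 (2018), pp. 54--82.
\item\label{Wi21} G. Wilken, {\it Pure $\Sigma_2$-elementarity beyond the core},
Annals of Pure and Applied Logic 172 (2021), 103001.
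\end{enumerate}

\end{document}
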